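\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bdd}{\partial}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title[Standardizing a Heegaard diagram]{Standardizing a Heegaard diagram of the $3$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An explicit, triply exponential bound is given for the number of handle slides needed to make a Heegaard diagram of $S^3$ standard. No stabilization is allowed. The same bound holds for the number of Andrews--Curtis moves needed to trivialize a thickenable balanced presentation of the trivial group.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Waldhausen \cite{Wa}, any Heegaard diagram of the $3$-sphere can be made standard by isotopies and handle slides, without raising its genus. How many slides are needed, in terms of the \emph{length} $\ell$ of the diagram, that is, its number of intersection points? In genus two the length can be reduced greedily \cite{HOT}, but this fails in higher genus \c{}\cite{Oc}. The parallel questions have explicit answers for Reidemeister moves on the unknot \cite{HL}, \cite{La1} and for moves on triangulations of $S^3$ \cite{Ki2}, \cite{Mi}. Moves on triangulations create new cells, however, so the sequences of diagrams that they produce involve stabilization.

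The question has an algebraic counterpart. Andrews and Curtis \cite{AC} conjectured that any balanced presentation $\langle x_1, \dots, x_g \mid r_1, \dots, r_g \rangle$ of the trivial group can be changed to $\langle x_1, \dots, x_g \mid x_1, \dots, x_g \rangle$ by three kinds of moves: inverting a relator, multiplying one relator by another, and conjugating a relator by some $x_i^{\pm 1}$. Bridson \cite{Br} and Lishak \cite{Li} showed that, when this is possible, the number of moves can outgrow every tower of exponentials of fixed height. Lackenby \cite{La2} has recently studied presentations that are \emph{thickenable}, meaning that their $2$-complexes embed in $3$-manifolds. He gives an explicit bound on the number of moves when stabilization is permitted. He also shows that stabilization is unnecessary, but remarks that he obtains no explicit bound without it, only a computable function. Here we supply such a bound, and its height is fixed. Combining Theorem \ref{thm:short} with Corollaries \ref{cor:slides} and \ref{cor:AC} gives:

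\begin{thm} \label{thm:main}
Let $F(\ell) = 2^{2^{2^{10^{10}\ell^3}}}$.
\begin{enumerate}
\item Given a Heegaard diagram of $S^3$ of length $\ell$, the same splitting has a standard diagram that meets it in at most $F(\ell)$ points.
\item The given diagram can be made standard by isotopies and at most $F(\ell)$ handle slides.
\item A thickenable balanced presentation of the trivial group, with relators of total length $\ell$, can be trivialized by at most $F(\ell)$ Andrews--Curtis moves.
\end{enumerate}
\end{thm}

Thus the behavior found by Bridson and Lishak cannot occur in a $3$-manifold. There is no reason to think that $F$ is close to the truth.

The point of view resembles that of Scharlemann's work on the genus $g+1$ Goeritz group of a handlebody \cite{Sc}, from which we take the term ``parallelism disk''. There an isotopy of a Heegaard surface is replaced by the motion of one arc, that motion is encoded by a parallelism disk, and outermost arcs and width are used to cut it into simple pieces. We build an isotopy that standardizes the splitting out of such motions, and charge each to the meridians that its parallelism disk crosses. The qualitative outline (simple points, sliding an edge into a level, clearing the disk bounded by a level cycle) is that of Scharlemann and Thompson \cite{ST1}, \cite{ST2}. It draws on Gabai's thin position \cite{Ga} and on an idea of Frohman \cite{Fr}; see also Otal \cite{Ot}. The starting position is supplied by a theorem of King \cite{Ki1}.

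Three things are added. We find a measure of complexity that grows only polynomially under each motion. We bound the number of motions, although a motion can create new critical points. And we keep the height function when the genus drops, so that King's exponential estimate is used only once.

\section{Stacking a handlebody in the $3$-sphere} \label{sect:stack}

Let $S^3 = V \cup_\Sigma W$ be a Heegaard splitting of genus $g \geq 1$. A \emph{cut system} for $V$ is a set of $g$ disjoint curves that bound disks in $V$ and together do not separate $\Sigma$. A \emph{diagram} is a transverse pair $(\alpha, \beta)$ of cut systems for $V$ and $W$. It is \emph{standard} if $|\alpha_i \cap \beta_j| = \delta_{ij}$.

Identify the complement of two points in $S^3$ with $S^2 \times \mathbb{R}$, and let $h$ be the height function. A \emph{plate} is a set $Q \times [t - \epsilon, t + \epsilon]$, with $Q \subset S^2$ a disk or an annulus. It has top and bottom \emph{faces}, a \emph{wall} $\bdd Q \times [t - \epsilon, t + \epsilon]$, a \emph{waist} $\bdd Q \times \{t\}$ and a \emph{slab} $S^2 \times [t - 2\epsilon, t + 2\epsilon]$. A \emph{tube} is a copy of $D^2 \times I$ whose cross-sections are level and have strictly increasing heights.

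\begin{defin}
$V$ is \emph{stacked} if it is a union of plates, with disjoint slabs, and of disjoint tubes. Each tube runs from the interior of a top face to the interior of a bottom face, otherwise misses the plates, and is vertical in the slabs. At most one plate is annular. That plate comes with a \emph{cross-cut}, a vertical disk lying over a spanning arc of $Q$ and missing the tubes.
\end{defin}

A disk plate has \emph{type} $(b, a)$ if $b$ tubes are attached below and $a$ above. It is \emph{extremal} if $ab = 0$. The interval of heights between two consecutive plates is a \emph{gap}, and the number of tubes that cross a gap is its \emph{width}. The set $\M$ of \emph{marked curves} consists of the boundary of one cross-section of each tube, the waists, and the boundary of the cross-cut.

A stacked handlebody will always carry two further objects, in general position. One is a collection $\Delta$ of disjoint properly embedded disks that cut $W$ into balls; inessential and parallel disks are allowed. The other is a finite graph $A \subset \Sigma$, which will keep track of the given diagram. Let $G = A \cup \bdd \Delta$, and define the \emph{complexity}
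$$N = \max \{ 100, \ |G \cap \M| + |A \cap \bdd \Delta| \}.$$
Let $c(V, A)$ be the least number of points in which a standard diagram meets $A$, transversally and away from its vertices. Isotopies of $S^3$ carry $A$ and $\Delta$ along with $V$, so they do not change $c(V, A)$. Our goal is to bound this number.

Two standard facts will be used repeatedly. First, if $\Delta$ is $\bdd$-compressed and both of the resulting disks are kept, it still cuts $W$ into balls. Second, suppose $\Sigma$ is pushed across a ball, so that a disk $D \subset \Sigma$ is replaced by a disk $D'$. The isotopy can be chosen to induce any homeomorphism $D \to D'$ that fixes the boundary. So we may arrange that $G \cap D'$ lies in a prescribed small disk, except for one arc running to that disk from each point of $G \cap \bdd D'$. Call this \emph{combing} $G$.

A \emph{generic level} is a level sphere $P$ that is transverse to $\Delta$ and contains no face. A disk component of $V \cap P$ is a \emph{spot}. An arc of $\Delta \cap P$ with both ends on one spot is a \emph{loop}, and the loop is \emph{trivial} if it cuts off a disk from $W \cap P$.

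\begin{defin}
A stacked handlebody is \emph{tidy} if:
\begin{enumerate}
\item Each disk plate meets at least two tubes, and none has type $(1,1)$.
\item $G$ meets the side of each tube, and each wall, in disjoint monotone spanning arcs. It misses the wall and the unused face of each extremal plate.
\item $\Delta$ is vertical in the slabs. Elsewhere $h|\Delta$ is a Morse function with distinct critical values.
\item No generic level contains a trivial loop.
\end{enumerate}
\end{defin}

\begin{lemma} \label{lemma:tidy}
A stacked handlebody can be made tidy, keeping its complexity at most $N^3$. This only deletes plates and tubes, or merges tubes.
\end{lemma}

\begin{proof}
A disk plate with just one tube forms, with that tube, a ball attached to another plate. Push it into that plate; call this \emph{pruning}. A plate of type $(1,1)$ can be absorbed into a tube. This achieves (1), and only removes marked curves.

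For (2), stretch a thin neighborhood of each marked cross-section over its tube, and of each waist over its wall. This can be done preserving the cross-cut. On an extremal plate, expand a small disk that misses $G$ until it covers the wall and the unused face. The complexity does not rise. For (3), flatten each plate into a level, put the interior of $\Delta$ in general position, and inflate the level back into a slab.

If some generic level contains a trivial loop, take an innermost one. Remove any closed curves of intersection from the disk it cuts off, by an isotopy of $\Delta$ rel $\bdd$, and $\bdd$-compress $\Delta$ along this disk. Push the two new subarcs of $\bdd \Delta$ off the ends of the tube or wall that contains them, and restore (3). This lowers $|\bdd \Delta \cap \M|$ by two, leaves $|A \cap \M|$ unchanged, and adds at most $2N$ points to $A \cap \bdd \Delta$. After at most $N/2$ repetitions (4) holds, and the complexity is at most $N + N^2$.
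\end{proof}

There are two situations in which the genus can be lowered. Call a tidy $V$ \emph{split} if $\bdd \Delta$ misses some cross-section of a tube, or the waist of some non-extremal disk plate.

\begin{lemma} \label{lemma:split}
If $V$ is split, there are stacked Heegaard handlebodies $V_1, V_2$ of positive genera summing to $g$, with
$$c(V, A) \leq c(V_1, A_1) + c(V_2, A_2).$$
Each has complexity at most $2N$, and neither has a gap wider than the widest gap of $V$.
\end{lemma}

\begin{proof}
Let $\mu \subset V$ be the level disk whose boundary misses $\bdd \Delta$. Since $\Delta$ cuts $W$ into balls, $\bdd \mu$ also bounds a disk in $W - \Delta$. The two disks form a sphere that divides $S^3$ into balls $B_1$ and $B_2$. Let $V_i = V \cap B_i$, regarding the end of a severed tube as a plate. By (1), each $V_i$ has positive genus. Its complement is obtained by attaching a ball to $W \cap B_i$ along a disk, so it is cut into balls by $\Delta \cap B_i$.

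Let $A_i$ be the union of $A \cap B_i$ with the cone, in $\mu$, on $A \cap \bdd \mu$. A standard diagram for $V_i$ can be pushed radially off $\mu$ without changing the number of its intersections with $A_i$. Two such diagrams together form a standard diagram for $V$.
\end{proof}

\begin{lemma} \label{lemma:destab}
Suppose $V$ has an annular plate, and one component of its waist bounds a level disk $D \subset W$. Then cutting $V$ along the cross-cut gives a stacked Heegaard handlebody $V_0$ of genus $g - 1$, of complexity at most $N^3$, with
$$c(V, A) \leq c(V_0, A_0) + N.$$
\end{lemma}

\begin{proof}
Let $m$ be the boundary of the cross-cut. It meets $\bdd D$ once. Remove closed curves from $\Delta \cap D$, and $\bdd$-compress $\Delta$ along outermost arcs in $D$ until the two are disjoint. This adds at most $N$ arcs to $\bdd \Delta$, each parallel to a subarc of $\bdd D$. Now $\Delta$ cuts $W_1 = W - \eta(D)$ into balls, where $\eta$ denotes a regular neighborhood.

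The closure of $S^3 - (V_0 \cup W_1)$ is a ball $Z$, a neighborhood of the union of $D$ and the cross-cut. Its boundary is the union of disks $T_0 \subset \bdd V_0$ and $T_1 \subset \bdd W_1$. Outside these disks, both surfaces agree with the complement in $\Sigma$ of the punctured torus $T = \eta(m \cup \bdd D)$. We may assume $|G \cap \bdd T| \leq 4N$. Replace $A \cap T$ by a cone in $T_1$, meeting $\bdd \Delta$ at most $8N^2$ times. Then push $\bdd W_1$ across $Z$ to $\bdd V_0$, and comb. This defines $A_0$ and a disk system for the complement of $V_0$. The only marked curve of $V_0$ that meets $T_0$ is the new waist, and it does so in one arc. So the complexity is at most $5N + 9N^2$.

A standard diagram for $V_0$ can be pushed radially off $T_0$. Adding $m$ and $\bdd D$ then gives a standard diagram for $V$.
\end{proof}

\section{Parallelism disks for level arcs} \label{sect:parallel}

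In this section $V$ is tidy and not split. Suppose an arc $\gamma$ of $\Delta \cap P$ cuts off a subdisk $E$ from $\Delta$, and let $\delta = E \cap \Sigma$. We say that $E$ \emph{passes over} a spot of $P$, or over the corresponding tube, if the interior of $\delta$ meets that spot. Call $E$ a \emph{parallelism disk based at $p$} if $p$ is a cross-section of a tube, $p$ contains exactly one end of $\gamma$, and $E$ does not pass over $p$. It is an \emph{upper} or a \emph{lower} disk according to the side of $P$ on which it lies along $\gamma$. A spot is \emph{simple} if it has no loops.

\begin{lemma} \label{lemma:simple}
Let $P$ be a generic level.
\begin{enumerate}
\item Suppose the interior of a disk $D \subset P$ meets $V$ in a nonempty collection of spots, and no loop at these spots leaves $D$. Then one of them is simple.
\item If $P$ lies in a gap, or contains the waist of a non-extremal disk plate, then it has at least two simple spots.
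\item Given a nonempty set of simple cross-sections in $P$, there is a parallelism disk that is based at one of them and passes over none of them.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), if there are loops in $D$ take an innermost one. It is not trivial, so it encloses a spot, and that spot is simple. For (2), if there is a loop then the same argument finds a simple spot on each side of it. If there is none then all spots are simple. Since $V$ is not split there is an arc, and so there are at least two spots.

For (3), each of the given spots meets $\bdd \Delta$. Among the arcs of $\Delta \cap P$ that have an end on one of them, choose one that is outermost in $\Delta$. Its ends lie on different components of $V \cap P$, and the disk that it cuts off is as required.
\end{proof}

Suppose $E$ is an upper disk based at $p$, in a level $P = S^2 \times \{t\}$ that either lies in a gap or contains a waist. Replace $E$ by a parallel copy, disjoint from $\Delta$. If $P$ lies in a gap, insert a thin slab about it. Let $B \subset P$ be a narrow band around $\gamma$ and let $H = B \times [t - \epsilon, t + \epsilon]$. Let $U$ be a short segment of the tube through $p$, immediately above height $t + \epsilon$. To \emph{slide across $E$} is to replace $V$ by
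$$V' = (V \cup H) - U.$$
For a lower disk, $U$ is taken below instead.

The handlebody $V'$ is again stacked. The band and the two components of $V \cap P$ that it joins determine a plate, which we enlarge slightly. The free end of the severed tube is a plate with one tube, which we call a \emph{tip}. If a new plate lies at the same height as another plate, move it slightly down if $E$ is upper, and up if $E$ is lower.

A \emph{pair} consists of an upper and a lower disk, at the same level in a gap and lying in disjoint parallel copies of $\Delta$, at least one of which does not pass over the base of the other. To \emph{slide across a pair} is to make both modifications. If the two bands join the same two spots, the result has an annular plate; take its cross-cut across one of the bands. We will use pairs only when $V$ has no annular plate.

\begin{lemma} \label{lemma:slide}
A slide across a parallelism disk, or across a pair, is realized by an isotopy of $S^3$ after which the complexity is at most $N^4$.
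\end{lemma}

\begin{proof}
Consider first one disk $E$. Thicken $E - H$ to a thin \emph{fin}. The union of $H$ and the fin is a ball, which meets $V$ in a neighborhood of $\delta$. Push $\Sigma$ across this ball to get a handlebody $V^+$. Since $\delta$ is parallel to a subarc of $\bdd \Delta$, it crosses each of $G$ and $\M$ at most $N$ times. Each arc of $G$ that crossed $\delta$ may be taken to run over one side of the fin, once around $H$, and back over the other side.

The arc $\delta$ runs along $U$ exactly once. So the union of $U$ and the fin is a ball that meets $\bdd V^+$ in a disk. Pushing across it takes $V^+$ to $V'$. The disk that appears in $\bdd V'$ consists of the two ends of $U$, joined by a strip that follows $\delta$ and then a face of $H$. If $k$ arcs of $G$ ran along $U$, the boundary of this disk meets $G$ at most $2k + 4N$ times. Comb $G$ into the end of the tip. Then at most $2k + 4N$ arcs of $G$ run along the strip. Here $k \leq N$, so there are at most $6N$ of them.

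For a pair, order the disks so that the second does not pass over the base of the first. One is upper and the other lower, so the second misses the segment $U$ used by the first. It also misses the first fin and band. It is therefore untouched by the first isotopy, and the construction can be repeated. This time $k \leq N + 6N^2$, so at most $15N^2$ arcs run along the second strip.

Away from the new bands, the marked curves of $V'$ run parallel to $\M$, at most five times over. On each thickened band they consist of two level arcs and perhaps the boundary of a cross-cut. So each strip is crossed at most $6N$ times by marked curves. The number $|A \cap \bdd \Delta|$ has not changed. Hence the complexity is at most
$$N + 5N + 4N + 6N(6N + 15N^2) \leq N^4. \qedhere$$
\end{proof}

\begin{lemma} \label{lemma:pair}
If a gap has an upper disk at its highest levels and a lower disk at its lowest levels, then it contains a pair.
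\end{lemma}

\begin{proof}
The critical values of $h|\Delta$ divide the gap into intervals. Within each, the pattern of arcs is constant, so parallelism disks persist. Call a parallelism disk \emph{minimal} if it is based at a simple spot and passes over no simple spot of its level. By Lemma \ref{lemma:simple} every interval has a minimal disk. Call two disks \emph{compatible} if one does not pass over the base tube of the other. Two minimal disks in the same interval are compatible.

Let $E$ be an upper disk, and let $P'$ be a lower generic level, in the same interval or the next one down. We claim that some minimal disk $E'$ at $P'$ is compatible with $E$. If $E$ passes over no tube that is simple at $P'$, any minimal disk will do. Otherwise $E$ contains an arc of $\Delta \cap P'$ with an end on a simple spot. An outermost such arc in $E$ cuts off a minimal disk $E' \subset E$. Since $E$ does not pass over its own base, neither does $E'$. This proves the claim.

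Apply the claim repeatedly, starting at the top of the gap. Either some $E'$ is a lower disk, or we reach a minimal upper disk in the lowest interval. In the second case, apply the upside-down claim to the given lower disk, within that interval. It yields either a compatible upper disk or a minimal lower disk. In all cases we obtain a height $t$, an upper disk just above $t$, and a compatible lower disk just below $t$.

There is a vector field $X$ on $W$ that is tangent to $\Sigma$, is transverse to $\Delta$, and satisfies $dh(X) = 1$ near height $t$. Indeed, co-orient $\Delta$ so that its normal points up at the critical point at height $t$, if there is one. The conditions on $X$ are then convex and can be met locally. Flowing $\Delta$ briefly backward and forward along $X$ gives two disjoint parallel copies. The first carries the upper disk down to height $t$, and the second carries the lower disk up to it.
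\end{proof}

\begin{lemma} \label{lemma:clear}
Suppose $V$ has an annular plate, and all widths are at most $n$. After at most $n$ slides, each followed by tidying, either $V$ is split or Lemma \ref{lemma:destab} applies. No width rises above $n$.
\end{lemma}

\begin{proof}
Let $D$ be one of the two disks complementary to the annulus, in the level of its waist. At most $n$ tubes cross $D$. If there are any, Lemma \ref{lemma:simple} gives a parallelism disk based at a spot $p \subset D$. Slide across it. If the band ends on $\bdd D$, then $p$ is absorbed into the annular plate. Otherwise a new plate is formed and moved off the level, and only one of the two tubes involved still crosses $D$. Either way fewer tubes cross $D$. A newly created gap is narrower than the old gap next to it.
\end{proof}

\section{Connection to width} \label{sect:width}

It remains to produce an annular plate. In the next two propositions $V$ is tidy, is not split, has no annular plate, and has all widths at most $n$. Each slide is understood to be followed by tidying. Order handlebodies lexicographically, first by greatest width and then by the number of gaps that attain it. Say that $V$ becomes \emph{thinner} if it moves down in this order.

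Here is the effect of a slide across a pair in a gap of width $m$, when no annular plate is formed. If the two bands share no spot, there is a new plate of type $(2,1)$ below a new plate of type $(1,2)$. If they share one spot, there is one new plate, of type $(2,2)$. There is also a tip below the new plates and a tip above them. Once the tips are pruned, the gap has been replaced by gaps of widths $m-1, m-2, m-1$ or $m-1, m-1$. No other width has risen. If an annular plate is formed, the gap is replaced by two gaps of width at most $m-1$.

Note also that a plate $Q \times [t - \epsilon, t + \epsilon]$ of type $(b, 0)$ has an upper disk at the levels just below it. At such a level, the arcs of $\Delta$ lying under the plate are copies of the arcs of $\bdd \Delta$ on its bottom face, and none of them crosses $\bdd Q$. By Lemma \ref{lemma:simple}(1), one of them joins distinct spots. The vertical strip above it is the required disk. Symmetrically, there is a lower disk just above a plate of type $(0, a)$.

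\begin{prop} \label{prop:thin}
After at most $2n$ slides, $V$ is split, or has an annular plate, or is thinner. At most two plates are added, and no width rises above $n$.
\end{prop}

\begin{proof}
Choose a widest gap, lying between a lower plate $u$ and an upper plate $v$. If $v$ has type $(b, a)$ then $b \geq a$, so $b \geq 2$ by tidiness. Similarly, at least two tubes are attached to the top of $u$.

If $v$ is extremal, there is an upper disk at the top of the gap. Otherwise consider the level of the waist of $v$. By Lemma \ref{lemma:simple} it has a simple spot other than that of $v$, and a parallelism disk $E$ based there. There are three cases.

\emph{$E$ is a lower disk.} Slide across it. The severed tube crosses our gap and is pruned, so the gap narrows. If a new plate is formed it lies just above $v$, and the gap between the two is narrower than the old gap above $v$. So $V$ is thinner.

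\emph{$E$ is an upper disk whose level arc ends on $v$.} Slide across it. No plate is added and no width rises. If pruning narrows our gap, $V$ is thinner. If not, $v$ has gained a tube on its bottom face, and $u$ has lost none from its top face. In that case begin again with the same gap.

\emph{$E$ is an upper disk whose level arc misses $v$.} Since $\Delta$ is vertical in the slab of $v$, the disk $E$ extends down to an upper disk at the top of the gap.

Treat $u$ symmetrically. The second case can recur at most $n - 2$ times for each of $u$ and $v$. So unless $V$ has already become split or thinner, we arrive at an upper disk at the top of the gap and a lower disk at the bottom. Slide across the pair given by Lemma \ref{lemma:pair}.
\end{proof}

Proposition \ref{prop:thin} alone would allow exponentially many steps, since the number of plates might multiply each time the greatest width drops. A second measure prevents this. Assign to a plate of type $(b, a)$ a word in the letters $-$ and $+$:
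$$(-)^{b-1}(+)^{a-1} \ \text{ if } ab \neq 0, \qquad (-)^b \ \text{ if } a = 0, \qquad (+)^a \ \text{ if } b = 0.$$
Concatenate these words from bottom to top, and regard the letters as $\pm 1$. The partial sums lie between $0$ and $n$, and at the end of each plate the partial sum is the width of the next gap. Define the \emph{area} of $V$ to be the total of all the partial sums. With $K$ plates there are $K + g - 1$ tubes, so the area is at most $2n(K + g)$.

Consider the effect of pruning a tip of type $(0, 1)$, whose tube ends on a plate of type $(b, a)$. Let the letter $+$ of the tip be in position $i$, and write $s_i$ for the $i$th partial sum.

\begin{itemize}
\item If $b \geq 2$, this $+$ is deleted, along with a $-$ in some position $j > i$. The area falls by $s_i + s_j + (j - i - 1) \geq 2s_i - 1$.
\item If $b = 1$, this $+$ moves up to that plate. The area falls by $2$ for each $-$ that it passes.
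\end{itemize}

Tips of type $(1, 0)$ behave symmetrically. In particular tidying never raises the area.

\begin{prop} \label{prop:area}
If $V$ has more than $12gn$ plates, then one slide across a pair either creates an annular plate or lowers the area. In the second case $V$ does not move up in the order of thinness.
\end{prop}

\begin{proof}
At most $2g - 2$ plates meet three or more tubes. All the others are \emph{maxima}, of type $(2,0)$, or \emph{minima}, of type $(0,2)$. So there is a run of $5n + 1$ consecutive plates, all maxima or minima. At most $n/2$ consecutive plates can be of the same one of these two types. Hence, among the middle $n + 1$ plates of the run, some minimum is followed directly by a maximum. Let $m$ be the width of the gap between them. By Lemma \ref{lemma:pair} this gap contains a pair. Slide across it, and suppose that no annular plate is formed.

Before pruning, the slide inserts the word $--++$ at a place where the partial sum is $m$. This raises the area by $4m - 4$. Now prune the upper tip. If its tube ends on a plate with $b \geq 2$, the area falls by at least $2m - 1$. If $b = 1$, that plate is neither a maximum nor a minimum, so the tube passes at least $2n$ plates of the run. Among these, the minima outnumber the maxima by at most $n/2$. So the $+$ passes at least $n$ letters $-$, and the area falls by at least $2n \geq 2m - 1$.

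In the same way, pruning the lower tip lowers the area by at least $2m - 1$. The net change is negative. The last statement follows from the description above of a slide across a pair.
\end{proof}

\begin{thm} \label{thm:count}
Suppose a stacked Heegaard handlebody $V$ has genus $g$, complexity $N$, at most $K$ plates, and all widths at most $n$, where $n \geq 1$. Then
$$c(V, A) \leq g \, N^{3 \cdot 12^s}, \qquad \text{where } s = (1001 g^2 n^4)^g K.$$
\end{thm}

\begin{proof}
First make $V$ tidy. By a \emph{step} we mean a slide, or an application of Lemma \ref{lemma:split} or \ref{lemma:destab}, followed by tidying. A step raises the complexity at most to its twelfth power, adds at most two plates, and keeps all widths at most $n$.

Proceed as follows. If $V$ is split, use Lemma \ref{lemma:split}. If not, and there is an annular plate, use Lemmas \ref{lemma:clear} and \ref{lemma:destab}. Otherwise use Proposition \ref{prop:area} if there are more than $12gn$ plates, and Proposition \ref{prop:thin} if there are not. We count the steps taken until the genus drops.

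Proposition \ref{prop:thin} is applied only when there are at most $12gn$ gaps, and $V$ is strictly thinner at each successive application. So it is applied at most $12gn^2$ times. Before its first application, Proposition \ref{prop:area} is used at most $2n(K + g)$ times. After each application the area is at most $2n(12gn + 2 + g) \leq 30gn^2$, and this bounds the next sequence of uses of Proposition \ref{prop:area}. So the genus drops after at most
$$2n(K + g) + 12gn^2(2n + 30gn^2) + n + 1 \leq 500 g^2 n^4 K$$
steps. At that point each resulting handlebody has at most $1001 g^2 n^4 K$ plates.

Continue with each resulting handlebody of positive genus. Along any branch of this process the genus drops at most $g$ times, so there are at most $s$ steps. Hence the complexity never exceeds $N^{3 \cdot 12^s}$. In all, Lemma \ref{lemma:destab} is applied exactly $g$ times. The inequalities in Lemmas \ref{lemma:split} and \ref{lemma:destab} now give the result.
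\end{proof}

\section{Connection to the Andrews--Curtis conjecture} \label{sect:AC}

To get started we need a stacked position with few plates. This comes from the following theorem, which King proved using almost normal spheres.

\begin{thm}[King \cite{Ki1}; see also \cite{Ki2}] \label{thm:king}
The $1$-skeleton of a simplicial triangulation of $S^3$ with $t$ tetrahedra can be put in Morse position with respect to $h$ with at most $2^{200t^2}$ critical points.
\end{thm}

For the rest of the paper let $(\alpha, \beta)$ be a diagram of $S^3$ of genus $g \geq 1$ and length $\ell$, and let
$$L = 2^{2^{2^{4 \cdot 10^9 \ell^3}}}.$$
Note that $L^5 \leq F(\ell)$. Since $H_1(S^3) = 0$, every curve of each system meets the other system, so $g \leq \ell$.

\begin{thm} \label{thm:short}
The splitting has a standard diagram $(\alpha^*, \beta^*)$ that meets $\alpha \cup \beta$ in at most $L$ points.
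\end{thm}

\begin{proof}
The graph $\alpha \cup \beta$ has $\ell$ vertices and at most $4\ell$ complementary regions. Add non-separating arcs in these regions, ending at vertices, until all of the regions are disks. By Euler's formula there are then at most $7\ell$ edges. Together with the disks bounded by $\alpha$ and $\beta$, this gives a cell structure on $S^3$ with two $3$-cells. Its $2$-cells have at most $16\ell$ sides in total. Its second barycentric subdivision is therefore a simplicial triangulation with at most $24 \cdot 4 \cdot 16\ell = 1536\ell$ tetrahedra. The $1$-skeleton contains a spine of $V$ that is a wedge of $g$ circles, dual to the disks bounded by $\alpha$.

Apply Theorem \ref{thm:king}. Make the wedge point a local maximum, at the cost of at most $2g$ new minima. Then $V$ is isotopic to a stacked neighborhood of the spine, with one plate for each local extremum. The numbers of plates and of tubes are at most
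$$K = n = 2^{5 \cdot 10^8 \ell^2}.$$
All the plates are extremal, and the marked curve of each tube is a parallel copy of some $\alpha_i$. Let $A = \alpha \cup \beta$, and let $\Delta$ be bounded by a parallel copy of $\beta$. After pushing $G$ off the waists we have $N \leq 100 + \ell + 2\ell n$.

The number $s$ in Theorem \ref{thm:count} satisfies
$$\log_2 s \leq \ell \, (10 + 2\ell + 2 \cdot 10^9 \ell^2) + 5 \cdot 10^8 \ell^2 \leq 3 \cdot 10^9 \ell^3.$$
Hence $c(V, A) \leq g N^{3 \cdot 12^s} \leq L$.
\end{proof}

An \emph{exchange} replaces one curve of a cut system by a curve that is disjoint from the system, so that the result is again a cut system.

\begin{cor} \label{cor:slides}
The diagram $(\alpha, \beta)$ can be made standard by isotopies and at most $F(\ell)$ handle slides.
\end{cor}

\begin{proof}
Suppose $\beta$ meets $\beta^*$. Choose disks in $W$ bounded by the two systems and meeting only in arcs. Then $\bdd$-compress a $\beta$-disk along an outermost subdisk of a $\beta^*$-disk. One of the two resulting curves gives an exchange, and this lowers $|\beta \cap \beta^*|$ by at least two. Two disjoint cut systems are related by at most $g$ exchanges. So at most $2L$ exchanges take $\beta$ to $\beta^*$.

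Consider an exchange that replaces $\beta_j$ by $\beta'$. Cutting $\Sigma$ along the system gives a planar surface, in which $\beta'$ separates the two copies of $\beta_j$. So $\beta'$ cobounds a planar surface $R$ with one copy of $\beta_j$ and at most $2g - 2$ copies of other curves of the system. Sliding $\beta_j$ over these other copies turns it into $\beta'$. The same argument applies to $\alpha$, so $8gL$ slides suffice.
\end{proof}

\begin{cor} \label{cor:AC}
A thickenable balanced presentation of the trivial group, with relators of total length $\ell$, can be trivialized by at most $F(\ell)$ Andrews--Curtis moves.
\end{cor}

\begin{proof}
A regular neighborhood of the $2$-complex is a compact contractible $3$-manifold. By Perelman's proof of the Poincar\'e conjecture \cite{MT} it is a ball. Its handle structure gives a diagram $(\alpha, \beta)$ of $S^3$ of length $\ell$. The generators are dual to $\alpha$, and $r_j$ is the word that $\beta_j$ spells as it crosses $\alpha$.

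Keep $\alpha$ fixed, and follow the exchanges from $\beta$ to $\beta^*$ described above. Each new curve is either a curve of $\beta^*$, or is made from an arc of the previous system and an arc of $\beta^*$. So each system in the sequence meets $\alpha$ at most $3L^2$ times.

For a single exchange, $\alpha$ meets the planar surface $R$ in at most $6L^2$ arcs. Join a point of $\beta'$ to the other components of $\bdd R$ by paths that are otherwise disjoint, each crossing each of these arcs at most once. This expresses the word of $\beta'$ as a product of at most $2g - 1$ conjugates of current relators or their inverses. The conjugating words have length at most $10L^2$, and the $j$th relator occurs exactly once. Such a replacement takes at most $100gL^2$ moves. So after at most $200gL^3$ moves the relators are the words spelled by $\beta^*$.

The complement of $\alpha^* \cup \beta^*$ in $\Sigma$ is connected, and $\alpha$ meets it in at most $L$ arcs. Join a base point to each $\beta^*_j$ by a path in this complement that crosses $\alpha$ at most $L$ times. The resulting loops form the basis of $\pi_1(V)$ dual to $\alpha^*$. So at most $2gL$ conjugations turn the relators into a free basis, of total length at most $3gL$.

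By Whitehead's theorem \cite[Section I.4]{LS}, a basis of total length greater than $g$ can be shortened by a Whitehead automorphism. Hence our basis is the image of $(x_1, \dots, x_g)$ under a product of at most $3gL + 1$ Whitehead automorphisms. Each of these is a product of at most $20g$ automorphisms of the forms $x_i \mapsto x_i^{-1}$ and $x_i \mapsto x_i x_j$. A product of $k$ such automorphisms can be undone by at most $3k$ inversions and multiplications of relators. The total number of moves is less than $L^5 \leq F(\ell)$.
\end{proof}

\end{document}
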